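# Area-minimizing currents with an arbitrary closed set of true branch points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$ and let $K\subset\mathbb R^{d-2}$ be closed. We construct a smooth metric on $\mathbb R^{d+4}$, arbitrarily $C^\infty$-close to the Euclidean one, and a smoothly calibrated $d$-dimensional integral current whose singular set is exactly $K$. The current is locally irreducible, and every singular point is a branch point. This answers a question of Zhenhua Liu. For $d=3$ we do the same in codimension three, which we show is optimal for smooth calibrations.

## 1. Introduction

The singular set of a $d$-dimensional area-minimizing integral current has dimension at most $d-2$ (Almgren [A]). It is countably $(d-2)$-rectifiable (De Lellis–Minter–Skorobogatova [DMS], Krummel–Wickramasekera [KW]). Almgren asked whether it can be a Cantor set of non-integer dimension. The best known answers, all for smooth metrics, are these.

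* Simon [S] constructed stable minimal hypersurfaces whose singular set is any closed subset of $\mathbb R^{d-7}$. Liu [L3] proved that, for suitable parameters, they minimize area. Their singularities have non-planar tangent cones.
* Liu [L1] constructed, for each $\alpha\in[0,d-2]$, a smoothly calibrated current in a closed $(d+3)$-manifold with singular set of dimension $\alpha$. He also prescribed the Almgren strata of index at most $d-2$. In [L2] he extended this to almost any manifold. These currents are smooth immersions, and their singularities are crossings of two smooth sheets.

None of these examples has a *branch point*, that is, a singular point with a planar tangent cone. Branch points are the main difficulty in the regularity theory. Liu notes that his method cannot produce them, and asks for locally irreducible examples whose singular set consists of true branch points [L1, §§5.4, 5.7].

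There are related examples in other categories: almost-minimizers with wild flat singular sets [GS], $\mathbb Z/2$-harmonic forms with Cantor-type singularities [CH], and minimal submanifolds with stratified branch sets [FMM]. To my knowledge, no area-minimizing current with a fractal set of branch points was known.

Call $T$ *locally irreducible* if every point has arbitrarily small neighbourhoods in which each integral cycle supported in $\operatorname{spt}T$ is an integer multiple of $T$. We call the branch points of such a current *true branch points*.

Let $N$ be an oriented Riemannian manifold of dimension $d-2\ge1$, either closed or Euclidean space. For $c\ge3$ and coprime integers $2\le Q<P$, put
$$M=\mathbb C^2\times\mathbb R^{c-2}\times N,\qquad \gamma(t)=(t^Q/Q,\ t^P/P,\ 0),\qquad X_0(t,y)=(\gamma(t),y),$$
where $t\in\mathbb C$ and $y\in N$. Thus $\dim M=d+c$. Let $g_0$ be the product metric, and let $B_R$ be the ball of radius $R$ in $\mathbb C^2\times\mathbb R^{c-2}$. A family of tensors or maps is $O(\varepsilon)$ if each of its uniform $C^k$ norms is at most $C_k\varepsilon$. *Flat* means vanishing to infinite order.

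**Theorem 1.** *Assume one of the following:*

* *(A) $c=4$, $(Q,P)=(2,3)$, and $N$ is arbitrary;*
* *(B) $c=3$, $(Q,P)=(2,3)$, and $N=\mathbb R$ or $S^1$;*
* *(C) $c=4$, $(Q,P)$ is arbitrary, and $N=\mathbb R$ or $S^1$.*

*Let $K\subset N$ be any closed set. For all small $\varepsilon>0$ there are a smooth metric $g$ on $M$, a smooth calibration $\varphi$ for $g$, and a smooth proper injection $X:\mathbb C\times N\to M$ with the following properties.*

1. *The multiplicity-one cycle $T=X_\#[\![\mathbb C\times N]\!]$ is calibrated by $\varphi$, hence area-minimizing. It is locally irreducible.*
2. *$\operatorname{Sing}T=\{0\}\times K$.*
3. *At each singular point the unique tangent cone is a plane with multiplicity $Q$. Moreover, $X-X_0$ is flat along $\mathbb C\times K$.*
4. *$g-g_0$ and $X-X_0$ are $O(\varepsilon)$. Also $g=g_0$ outside a fixed set $B_R\times N$, and $X=X_0$ for $|t|\ge2$.*

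**Corollary 2.** *Let $d\ge3$ and $0\le\alpha\le d-2$. For some smooth metric, $\mathbb{CP}^2\times\mathbb T^d$ contains a smoothly calibrated $d$-cycle, homeomorphic to $S^2\times\mathbb T^{d-2}$, whose singular set has dimension $\alpha$ and consists entirely of true branch points. If $\alpha\ge d-3$, the same holds in the $(d+3)$-manifold $\mathbb{CP}^2\times\mathbb T^{d-1}$.*

**Theorem 3.** *Let $d$ be odd, and let $T$ be an integral $d$-cycle in a $(d+2)$-manifold, calibrated by a smooth form. Then every singular point of $T$ lies on a smooth arc of singular points.*

So codimension three in Liu's theorem cannot be lowered when $d$ is odd. For $d=3$, Corollary 2 gives every $\alpha$ in this optimal codimension.

One may take $K$ totally disconnected and of positive measure. Then the branch set has positive $\mathcal H^{d-2}$ measure, constant density $Q$ and constant branching order $P/Q$, yet it is nowhere a $(d-2)$-manifold. In Euclidean space, [KW] shows that such a branch set is a $C^{1,\mu}$ submanifold under a "no gaps" hypothesis. Our examples show that, for smooth metrics, positive measure cannot replace that hypothesis.

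We do not treat real-analytic metrics, nor branch sets of dimension $\alpha<d-3$ in codimension three.

## 2. Reduction to a local statement

Write $(u,v)$ for the coordinates on $\mathbb C^2$. The coordinate on $\mathbb R^{c-2}$ is $z\in\mathbb C$ if $c=4$, and $h\in\mathbb R$ if $c=3$. Let $\omega$ be the standard Kähler form of $\mathbb C^3$ or $\mathbb C^2$, respectively. The current $T_0$ parametrized by $X_0$ is calibrated by
$$\varphi_0=\begin{cases}\omega\wedge \mathrm{vol}_N&\text{in case (A)},\\ \omega\wedge dy+\operatorname{Re}(du\wedge dv)\wedge dh&\text{in case (B)},\\ \omega\wedge dy+\operatorname{Re}(du\wedge dv\wedge dz)&\text{in case (C)}.\end{cases}$$
The last two are the special Lagrangian and associative calibrations [HL]. Recall also from [HL] that wedging with the volume form of an orthogonal factor preserves comass.

Below, $c_0,C>0$ denote constants independent of $\varepsilon$. With $\tau=\max(|t|,|t'|)$ we have
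$$|\gamma(t)-\gamma(t')|\ge c_0\min(\tau,1)^{P-1}|t-t'|.\tag{2.1}$$
For $\tau=1$ this holds because $\gamma$ is injective and is an immersion away from $0$. The general case follows by scaling.

Fix $r_0>0$ with $4r_0<|\gamma(1)|$, and let $D=\{|t|\le3\}$. Fix a smooth function $f_0\ge0$ on $N$ with zero set $K$, flat on $K$, and bounded together with all its derivatives. Sections 3 and 4 prove the following.

**Proposition 4.** *For small $\varepsilon$ there are a smooth map $X_\varepsilon:D\times N\to M$, and a smooth metric $g_\varepsilon$ and $(d-1)$-form $\beta_\varepsilon$ on $B_{4r_0}\times N$, such that:*

* *$X_\varepsilon-X_0$, $g_\varepsilon-g_0$ and $\beta_\varepsilon$ are $O(\varepsilon)$, and $X_\varepsilon-X_0$ is flat along $D\times K$;*
* *$X_\varepsilon$ is injective, and is an immersion off $\{0\}\times K$;*
* *$\varphi_0+d\beta_\varepsilon$ is a calibration for $g_\varepsilon$ and calibrates the image of $X_\varepsilon$.*

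In case (A) the $N$-component of $X_\varepsilon$ will be $y$, so the difference $X_\varepsilon-X_0$ makes sense in all cases.

To globalize, we enlarge the metric in normal directions. This idea goes back to Harvey–Lawson and was developed by Zhang [Z]. A *shell* is a set $\{a\le|x|\le b\}\times N$ with $a>0$.

**Lemma 5.** *Let $S\subset\operatorname{int}S'$ be shells. Let $g'$ be a metric and $\varphi$ a closed $d$-form near $S'$, with $\varphi$ positive on $T_0$. Suppose that, outside $S$, the form $\varphi$ has comass at most $1$ and calibrates $T_0$.*

*(a) If $N$ is closed, $g'$ can be changed on a shell in $\operatorname{int}S'$ so that $\varphi$ is a calibration and calibrates $T_0$.*

*(b) If $(g',\varphi)=(g_0,\varphi_0)+O(\varepsilon)$, the change can be taken $O(\varepsilon)$, and $N$ may also be Euclidean.*

*Proof.* Consider $\Lambda(\xi)=\varphi(\xi)/|\xi|$ on the bundle of oriented $d$-planes. Let $\widetilde T$ be the submanifold of oriented tangent planes of $T_0$. We change the metric three times.

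First, $\nu=\{Y:(\iota_Y\varphi)|_{T_0}=0\}$ is a complement to the tangent bundle of $T_0$. Along $T_0$, make these two bundles orthogonal, keeping the metric on each. Extend the change by a cutoff in a thin tubular neighbourhood. Now the fibre derivative of $\Lambda$ vanishes on $\widetilde T$.

Second, extend the tangent planes of $T_0$ to a smooth plane field $\xi$. Let $\mu$ be the first-order Taylor polynomial of $\log\Lambda(\xi)$ in the directions normal to $T_0$, again multiplied by a cutoff. Multiply the metric by $e^{2\mu/d}$. Now $\Lambda=1$ and $d\Lambda=0$ on $\widetilde T$.

Outside $S$, the original $\Lambda$ already attained its maximum $1$ on $\widetilde T$. So both changes are supported in a shell $S''\supset S$ inside $\operatorname{int}S'$. In case (b) they are $O(\varepsilon)$, since they vanish for $(g_0,\varphi_0)$.

Third, let $G_i$ be the real and imaginary parts of $(Pv)^Q-(Qu)^P$, together with the coordinates of $\mathbb R^{c-2}$. These are regular defining equations for $T_0$ on $S'$. The function
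$$\mathcal Q(\xi)=\sum_i\big(G_i^2+|dG_i|_\xi|^2\big)$$
is comparable to the squared distance from $\pm\widetilde T$. By Taylor's theorem and compactness,
$$\max(\Lambda,0)^2\le1+C_1\mathcal Q\quad\text{over }S''.$$
In case (b) we may take $C_1\le C\varepsilon$. Indeed, let $\Lambda_0\le1$ be the function belonging to $(g_0,\varphi_0)$. Then $\Lambda-\Lambda_0$ is $O(\varepsilon)$ and vanishes to second order on $\widetilde T$. For Euclidean $N$ the constants are uniform by translation invariance of the model.

Add $C_1\chi\sum_i(G_i^2g+dG_i^2)$ to the current metric $g$, where $\chi\ge0$ is a cutoff equal to $1$ on $S''$. This leaves the induced metric on $T_0$ unchanged and decreases no area. Over $S''$ it multiplies $|\xi|^2$ by at least $1+C_1\mathcal Q(\xi)$. ∎

**Proof of Theorem 1, given Proposition 4.** Take a cutoff $\chi(t)$ equal to $1$ for $|t|\le1$ and to $0$ for $|t|\ge2$. Take a cutoff $\chi'$ equal to $1$ on $B_{2r_0}$ and supported in $B_{3r_0}$. Put
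$$X=X_0+\chi\,(X_\varepsilon-X_0),\qquad g'=g_0+\chi'(g_\varepsilon-g_0),\qquad \varphi=\varphi_0+d(\chi'\beta_\varepsilon).$$
By Proposition 4 and (2.1), $X$ is a proper injection and is an immersion off $\{0\}\times K$.

The pair $(g',\varphi)$ calibrates $T$ outside a fixed shell. On a larger shell, $T$ is an $O(\varepsilon)$ normal graph over $T_0$. It is therefore the image of $T_0$ under a diffeomorphism $O(\varepsilon)$-close to the identity. Pull back by this diffeomorphism, apply Lemma 5(b), and push forward. We obtain a metric $g$ in which $\varphi$ calibrates $T$ everywhere, and (4) holds. Also $\varphi=\varphi_0$ outside $B_R\times N$.

Clearly $\operatorname{Sing}T\subset\{0\}\times K$. Given $y_0\in K$, substitute $t=s^{1/Q}t'$ and $y=\exp_{y_0}(sy')$, and dilate by $1/s$. Since $X-X_0$ is flat along $\mathbb C\times K$, the rescaled maps converge smoothly and properly to $(t'^Q/Q,0,0,y')$ as $s\to0$. So the tangent cone is a plane with multiplicity $Q$. As $T$ has multiplicity one, the point is singular.

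Finally, $X$ is a homeomorphism onto $\operatorname{spt}T$, and $\{0\}\times K$ does not locally disconnect $\mathbb C\times N$. Hence each point has small neighbourhoods in which $\operatorname{Reg}T$ is connected. The constancy theorem and $\mathcal H^d(\operatorname{Sing}T)=0$ give local irreducibility. ∎

**Proof of Corollary 2.** There is a Kähler form $\omega'$ on $\mathbb{CP}^2$ that is Euclidean on any given ball of $\mathbb C^2$. To see this, use a potential $\psi(\log|x|^2)$ with $\psi''>0$, where $\psi'(s)=e^s$ for $s\le s_0$ and $\psi'(s)=Ce^s/(1+e^s)$ for large $s$. The closure of $\gamma(\mathbb C)$ is a cuspidal cubic, which is a topological sphere with one singular point.

Replace $\mathbb R^{c-2}$ by a large flat torus. In case (A), $(g_0,\varphi_0,T_0)$ then extends from $B_R\times N$ to a calibrated cycle in $\mathbb{CP}^2\times\mathbb T^2\times N$. Insert the solution of Theorem 1(A), with $N=\mathbb T^{d-2}$ and $\dim K=\alpha$.

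In case (B), extend $\varphi_0$ as $\omega'\wedge dy+d(\chi\operatorname{Re}(u\,dv))\wedge dh$, where $\chi=1$ on $B_{R+1}$ and $\chi$ is supported in $B_{R+2}$. The second term vanishes on $T_0$, so Lemma 5(a) makes this form a calibration. Insert the solution of Theorem 1(B), with $N=S^1$ and $\dim K=\alpha-(d-3)$. Then take the product with a flat $\mathbb T^{d-3}$. ∎

## 3. The local construction in case (A)

Put $f=\varepsilon f_0$ and $\sigma^2=|df|^2$. The map is explicit:
$$X_\varepsilon(t,y)=\big(t^2/2,\ t^3/3,\ f(y)\,t,\ y\big).$$
It has the mapping properties required in Proposition 4. We must find a calibration and a metric that stay smooth across $K$, where the curvature of the image is unbounded.

### 3.1. A comass criterion

The next lemma is in the spirit of the comass computations of Dadok–Harvey and Morgan for 3-forms.

**Lemma 6.** *Let $V,U$ be Euclidean spaces, with $V$ oriented, $\dim V=3$ and $\dim U\ge3$. Let $\psi=\mathrm{vol}_V+\psi'$ with $\psi'\in V^*\otimes\Lambda^2U^*$. For linear $A:V\to U$, write $(\mathrm{id}\oplus A)^*\psi=(1+B(A))\,\mathrm{vol}_V$. If $B(A)\le\frac12|A|^2$ for all $A$, then $\psi$ has comass one.*

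*Proof.* Graphs are dense among 3-planes. So it suffices to show $|1+B(A)|\le\prod_j(1+\lambda_j^2)^{1/2}$, where $\lambda_1\ge\lambda_2\ge\lambda_3\ge0$ are the singular values of $A$.

Write $Ae_j=\lambda_ju_j$ with orthonormal $e_j$ and orthonormal $u_j$. On the maps $e_j\mapsto x_ju_j$, the function $B$ is a quadratic form in $x$ with no square terms. Hence $|x|^2-2B(x)$ is positive semidefinite with unit diagonal. It therefore equals $|\sum x_jn_j|^2$ for some unit vectors $n_j$.

From $|\sum\lambda_jn_j|\le\sum\lambda_j$ we get $1+B\ge\operatorname{Re}\prod_j(1+i\lambda_j)$. This gives the lower bound.

If $\lambda_1\ge\lambda_2+\lambda_3$, then $|\sum\lambda_jn_j|\ge\lambda_1-\lambda_2-\lambda_3\ge0$. Hence
$$1+B\le\operatorname{Re}\big[(1+i\lambda_1)(1-i\lambda_2)(1-i\lambda_3)\big].$$
Otherwise the $\lambda_j$ are the sides of a triangle, and Heron's formula gives $|\lambda|^4\le4\sum_{j<k}\lambda_j^2\lambda_k^2$. Then $1+B\le1+\frac12|\lambda|^2\le\prod_j(1+\lambda_j^2)^{1/2}$. ∎

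### 3.2. Closed forms adapted to the cusp

Let $U=\mathbb C^2$, with coordinates $(u,v)$. At the point $(t^2/2,t^3/3)$ put $L=\partial_u+t\partial_v$. Define a field of endomorphisms of $U$ by $m(p_1,p_2)=(p_2,\,2u\,p_1)$. Then
$$m^2=2u\cdot\mathrm{id},\qquad mL=tL.$$
The matrix $m$ substitutes for $t$, which is not the restriction of a smooth function of $(u,v)$.

**Lemma 7.** *There are exact holomorphic polynomial 1-forms $\theta_j$ on $U$, for $j\ge0$, with $\theta_0=du$, $\theta_1=dv$ and $\theta_2=2u\,du$, such that at the point $(t^2/2,t^3/3)$*
$$\theta_j(L)=t^j,\qquad \sum_{i=0}^5(-1)^i\binom5i t^{5-i}\theta_{j+i}=0\quad\text{as a covector on }U.\tag{3.1}$$

*Proof.* Suppose $2a+3b=j+2$. Normalize the monomial $u^av^b$ so that it restricts to $t^{j+2}/(j+2)$ on the cusp. Its differential there is
$$t^j\,du+c_j\,t^{j-1}(dv-t\,du),\qquad c_j=\frac{3b}{j+2}.$$
For $j\in\{0,1,2,3,5\}$ there is exactly one such monomial. For every other $j$ there are at least two, so affine combinations realize any value of $c_j$. Choose $j\mapsto c_j$ to be the polynomial of degree at most $4$ that takes the five forced values. Its fifth differences vanish, which gives (3.1). ∎

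Sesquilinear forms are linear in the first argument. We write $b^*(p,p')=\overline{b(p',p)}$. To $b=\sum b_{jk}\theta_j\otimes\bar\theta_k$ we associate the 2-form $\hat b=\frac i2\sum b_{jk}\theta_j\wedge\bar\theta_k$, which is real if $b$ is Hermitian.

Consider polynomials $\pi$ in indeterminates $\zeta,\bar\zeta$ whose coefficients are smooth functions of $(z,y)$. Define $E$, linearly over these coefficients, by
$$E(\zeta^j\bar\zeta^k)=\theta_j\otimes\bar\theta_k.$$
Then $E(\bar\pi)=E(\pi)^*$, and $\widehat{E(\pi)}$ is exact on $U$ for fixed $(z,y)$. Note that $E(1+|\zeta|^2)$ is the standard Hermitian metric. Put
$$w=\operatorname{Re}(\bar z\zeta)-f|\zeta|^2.$$
At the point $X_\varepsilon(t,y)$ we have, for every $\pi$,
$$E(\zeta\pi)(L,\cdot)=t\,E(\pi)(L,\cdot),\qquad E(w^5\pi)(L,\cdot)=0.\tag{3.2}$$
The first identity follows from $\theta_j(L)=t^j$. For the second, expand the fifth power of $2w=(z-f\zeta)\bar\zeta+(\bar z-f\bar\zeta)\zeta$ and use $z=ft$. The terms divisible by $z-f\zeta$ contribute zero by the first identity. The remaining term is divisible by $(\bar z-f\bar\zeta)^5$, and contributes zero by (3.1).

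### 3.3. The closed form

Let $H=1+\frac12\sigma^2|\zeta|^2$. With divergence and gradient taken on $N$, define
$$\Phi_1=H^8(1+|\zeta|^2),\qquad (n+1)H\,\Phi_{n+1}=\operatorname{div}(\Phi_n\nabla f)\quad(1\le n\le4).$$
By induction, $\Phi_n$ is $H^{10-2n}$ times a real polynomial in $|\zeta|^2$ with coefficients smooth on $N$. Put
$$\Phi=\sum_{n=1}^5\Phi_nw^n,\qquad \rho=\sum_{n=1}^5n\Phi_nw^{n-1}.$$
With $*$ the Hodge star of $N$, define the closed form
$$\varphi=\Big(\tfrac i2dz\wedge d\bar z+\widehat{E(H\Phi_1)}\Big)\wedge\mathrm{vol}_N+d\Big(\widehat{E(\Phi)}\wedge *df\Big).$$
Since the $\theta_j$ are exact, $\varphi=\varphi_0+d\beta_\varepsilon$ with $\beta_\varepsilon=O(\varepsilon)$ on $B_{4r_0}\times N$.

We have $2\partial_{\bar z}\Phi=\zeta\rho$ and $\nabla w=-|\zeta|^2\nabla f$. The recursion therefore gives
$$\varphi=\big(\tfrac i2dz\wedge d\bar z+\hat a\big)\wedge\mathrm{vol}_N+\operatorname{Re}(\hat b\wedge d\bar z)\wedge *df,\tag{3.3}$$
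where
$$b=E(\zeta\rho),\qquad a=E\Big(\big(1-\tfrac12\sigma^2|\zeta|^2\big)\rho+\operatorname{div}(\Phi_5\nabla f)\,w^5\Big).$$

### 3.4. The metric

On Hermitian forms on $U$, define the operator
$$\mathcal Lk=k+\tfrac12\sigma^2k(m\cdot,m\cdot).$$
For small $\varepsilon$ it is invertible by a Neumann series. Put
$$b^\sharp=\tfrac12\big(b(\cdot,m\cdot)+b^*(m\cdot,\cdot)\big),\qquad k_0=\mathcal L^{-1}(a+\sigma^2b^\sharp),\qquad e_0=k_0(m\cdot,\cdot)-b.$$
We claim that
$$e_0(L,\cdot)=0\quad\text{at every point }X_\varepsilon(t,y).\tag{3.4}$$

Let $\kappa=E(\rho)$. By (3.2),
$$b(L,\cdot)=t\kappa(L,\cdot),\qquad a(L,\cdot)=\kappa(L,\cdot)-\tfrac12\sigma^2t\,b^*(L,\cdot).$$
Together with $mL=tL$, these give $(\mathcal L\kappa-a-\sigma^2b^\sharp)(L,\cdot)=0$. Since $mL=tL$, the operator $\mathcal L^{-1}$ preserves the forms that have $L$ in their kernel. Hence $k_0(L,\cdot)=\kappa(L,\cdot)$, and (3.4) follows.

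Using Euclidean norms, define a smooth semidefinite Hermitian form $W$ by
$$W(p,p)=|e_0(p,\cdot)|^2+|e_0(mp,\cdot)|^2.$$
Put $k=k_0+W$ and $e=k(m\cdot,\cdot)-b$. Since $m^2$ is a scalar, $W(mp,mp)\le CW(p,p)$. By Cauchy–Schwarz,
$$|e(p,\cdot)|+|e(mp,\cdot)|\le C\,W(p,p)^{1/2}.\tag{3.5}$$
When $f\equiv0$, the form $k_0$ is standard and $e_0=0$, because $\theta_0\circ m=\theta_1$ and $\theta_1\circ m=\theta_2$. So $k$ and $a$ are $O(\varepsilon)$-close to the standard metric.

Let $g_z$ be the metric on the $z$-plane whose complex-bilinear dual metric satisfies
$$\langle dz,d\bar z\rangle=2,\qquad\langle dz,dz\rangle=-2\sigma^2u.$$
Its area form is $(1-\sigma^4|u|^2)^{-1/2}\frac i2dz\wedge d\bar z$. Define
$$g_\varepsilon=(1-\sigma^4|u|^2)^{1/d}\,\big(\operatorname{Re}k\oplus g_z\oplus g_N\big).$$
This is a smooth metric, and $g_\varepsilon=g_0+O(\varepsilon)$. Its volume form on the $d$-plane of $(z,y)$-directions is exactly $\frac i2dz\wedge d\bar z\wedge\mathrm{vol}_N$.

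### 3.5. Verification

At a given point, choose an oriented orthonormal coframe $dy_1,\dots,dy_{d-2}$ of $N$ with $df=\sigma\,dy_1$, $\sigma\in\mathbb R$. By (3.3), $\varphi$ is the wedge product of a 3-form $\psi$ with the $g_\varepsilon$-volume form in the directions $y_2,\dots,y_{d-2}$. The form $\psi$ is as in Lemma 6, with $V$ the $(z,y_1)$-space.

Write a linear map $A:V\to U$ as $A=p\,dz+q\,d\bar z+r\,dy_1$, with $p,q,r\in U$. Direct substitution gives
$$B(A)=a(p,p)-a(q,q)-\sigma\operatorname{Re}\big(b(p,r)-b(r,q)\big),$$
$$\tfrac12|A|^2=k(p,p)+k(q,q)+\tfrac12k(r,r)-\sigma^2\operatorname{Re}k(m^2p,q).$$
The conformal factor in $g_\varepsilon$ does not affect $|A|$. Substitute $r=s-\sigma mp$, and use $\mathcal Lk-a-\sigma^2b^\sharp=\mathcal LW$. We obtain
$$\begin{aligned}\tfrac12|A|^2-B(A)={}&(k+a)(q,q)+\tfrac12k(s,s)+(\mathcal LW)(p,p)\\&-\sigma\operatorname{Re}b(s,q)-\sigma\operatorname{Re}e(p,s)-\sigma^2\operatorname{Re}e(mp,q).\end{aligned}\tag{3.6}$$
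The first line on the right is at least $c_0(|q|^2+|s|^2+W(p,p))$. By (3.5), the second line is bounded in absolute value by $C|\sigma|(|q|^2+|s|^2+W(p,p))$. So (3.6) is nonnegative for small $\varepsilon$. By Lemma 6, $\varphi$ is a calibration.

It remains to check equality on the image of $X_\varepsilon$. Where $f(y)\ne0$, the tangent plane is the sum of the $(y_2,\dots,y_{d-2})$-directions and the graph of
$$A=\frac tf\,L\otimes\vartheta,\qquad\vartheta=dz-t\sigma\,dy_1.$$
Here $q=s=0$, and $(\mathcal LW)(L,L)=0$ by (3.4). Thus $B(A)=\frac12|A|^2$.

Moreover, $\langle\vartheta,\vartheta\rangle=-2\sigma^2u+t^2\sigma^2=0$. So the real and imaginary parts of $\vartheta$ are orthogonal and of equal length. Hence $A$ has singular values $(\lambda,\lambda,0)$, and its graph has area element $1+\lambda^2=1+B(A)$. The plane is calibrated.

By continuity, equality holds at all points with $t\ne0$ over the closure of $\{f\ne0\}$. Over the interior of $K$ all the data are the standard ones. This proves Proposition 4 in case (A). ∎

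## 4. The local construction in cases (B) and (C)

Now $d=3$, and $\varphi_0$ is a constant 3-form on $\mathbb R^n$ with $n=6$ or $7$. Its $GL(n,\mathbb R)$-orbit is open in $\Lambda^3(\mathbb R^n)^*$ (see [H]). We solve the calibration equation to infinite order and absorb the flat error into the ambient structure. Absorbing a flat error into the metric is also the strategy of [S].

### 4.1. Absorbing flat errors

Let $\delta=|F|$, where $F:D\times N\to\mathbb C$ is smooth with $C^k$ bounds independent of $\varepsilon$, and let $Z=\{\delta=0\}\neq\emptyset$. We use two terms for functions on $\{\delta>0\}$.

* A function is *negligible* if each of its derivatives is bounded by $C\varepsilon\delta^j$ for every $j$.
* A function is *tame* if each of its derivatives is bounded by $C\delta^{-j}$ for some $j$.

The product of a tame and a negligible function is negligible.

**Lemma 8.** *Let $X=X_0+O(\varepsilon)$ on $D\times N$, and suppose that, for some integer $\ell\ge1$,*
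$$|X(p)-X(p')|\ge c_0\,\delta(p)^\ell|p-p'|\quad\text{for all }p,p'.\tag{4.1}$$
*Suppose $A:\{\delta>0\}\to GL(n,\mathbb R)$ maps the oriented tangent planes of $X$ to $\varphi_0$-calibrated planes, and $A-I$ is negligible. Then there are $g_\varepsilon$ and $\beta_\varepsilon$ as in Proposition 4 for the map $X$.*

*Proof.* By (4.1), the least singular value of $dX$ is at least $c_0\delta^\ell$. So the normal projection is tame, and the second fundamental form is bounded by $C\delta^{-2\ell}$.

For small $c_1$, the points $X(p)+\nu$ with $\nu$ normal at $p$ and $|\nu|<c_1\delta(p)^{2\ell}$ form an embedded tube. Indeed, suppose $X(p)+\nu=X(p')+\nu'$ with $\delta(p')\le\delta(p)$. Then
$$|X(p)-X(p')|^2=\langle X(p)-X(p'),\nu'-\nu\rangle\le Cc_1\delta(p)^{2\ell}|p-p'|^2,$$
which forces $p=p'$ by (4.1). The same argument shows that the tube misses $X(Z)$. On the tube, $p$ and $\nu$ are tame functions.

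Let $\chi$ be a cutoff, depending only on $|\nu|^2/(c_1\delta^{2\ell})^2$, that equals $1$ near $\nu=0$ and vanishes outside half the tube. By (4.1) and $\delta\le C\operatorname{dist}(\cdot,Z)$, points of the tube have distance at least $c_0\delta(p)^{\ell+1}$ from $X(Z)$. Hence $\chi$ times any negligible function extends by zero to a smooth $O(\varepsilon)$ function on $B_{4r_0}\times N$.

Multiply $A$ by a scalar, negligibly different from $1$, so that $\psi=A^*\varphi_0-\varphi_0$ vanishes on the tangent planes of $X$. Write $\psi=\psi_1+\psi_2+\psi_3$, where $\psi_j$ has exactly $j$ normal indices. Put
$$\beta_\varepsilon=\chi\,\iota_\nu\big(\psi_1+\tfrac12\psi_2+\tfrac13\psi_3\big),\qquad\varphi=\varphi_0+d\beta_\varepsilon.$$
At $\nu=0$ we have $d\beta_\varepsilon=\psi$, so $\varphi=A^*\varphi_0$ there.

Since the orbit of $\varphi_0$ is open, $\varphi=B^*\varphi_0$, where the matrix $B$ is a smooth function of the value of $\varphi$ and equals $I$ at $\varphi_0$. Along $X$, the matrix $AB^{-1}$ fixes $\varphi_0$. So $S=\log(AB^{-1})$ is negligible and lies in the Lie algebra of the stabilizer of $\varphi_0$.

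Put $B'=\exp(\chi S(p))B$ and $g_\varepsilon=B'^*g_0$. Then $\varphi=B'^*\varphi_0$ has comass one for $g_\varepsilon$. Along $X$, off $Z$, we have $B'=A$, so $\varphi$ calibrates $X$ there. In both applications below $Z$ is a null set. ∎

### 4.2. Formal solutions

Define a cross product by $\langle a\times b,\cdot\rangle=\varphi_0(a,b,\cdot)$, and write $t=t_1+it_2$. Consider the equation
$$\partial_2X=\partial_yX\times\partial_1X.\tag{4.2}$$
Evolution equations of this kind were used by Joyce and Lotay to construct special Lagrangian and associative submanifolds. On the complex factor $\partial_y\times a=ia$, so $X_0$ solves (4.2).

Prescribe $X$ on $\{t_2=0\}$. Equation (4.2) then determines its Taylor series in $t_2$ recursively. Each coefficient of $X-X_0$ is a polynomial, without constant term, in the derivatives of $(X-X_0)|_{t_2=0}$. Borel summation, with cutoffs in $t_2$ that do not depend on $y$ or $\varepsilon$, gives a smooth $X$ satisfying (4.2) to infinite order on $\{t_2=0\}$.

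Suppose all derivatives of $(X-X_0)|_{t_2=0}$ are bounded by constant multiples of a bounded weight $\mu(y,\varepsilon)$. Then the cutoffs can be chosen so that the same holds for $X-X_0$. Flatness over $K$ is inherited as well, term by term.

### 4.3. Case (C)

Let $\theta=1/(2P-2)$ and $f=\exp(-1/(\varepsilon f_0))$, extended by zero on $K$. All derivatives of $f$ are bounded by multiples of $f^{1-\theta}$, and $f^{1-\theta}\le C\varepsilon$. Put
$$X^1(t,y)=(t^Q/Q,\ t^P/P,\ f(y)t,\ y).$$
Let $X$ be given by §4.2, with $X=X^1$ for real $t$.

At $t=0$, equation (4.2) gives $dX=dX^1$. Hence $|\nabla_t(X-X^1)|\le Cf^{1-\theta}|t|$. With $\tau=\max(|t|,|t'|)$, inequality (2.1) and Young's inequality give
$$|X^1(t,y)-X^1(t',y)|\ge c_0(f+\tau^{P-1})|t-t'|,\qquad f^{1-\theta}\tau\le f^\theta(f+\tau^{P-1}).$$
So $X(t,y)-X(t',y)$ equals $X^1(t,y)-X^1(t',y)$ up to a small relative error. In particular it is nearly orthogonal to $\partial_y$. Since $\partial_yX=\partial_y+O(\varepsilon)$, we get
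$$|X(t,y)-X(t',y')|\ge c_0\big((f(y)+\tau^{P-1})|t-t'|+|y-y'|\big).$$
Thus $X$ is injective and is an immersion off $\{0\}\times K$. It satisfies (4.1) with $\delta=|t|$.

Let $A$ fix $\partial_1X$, $\partial_yX$ and the normal space, and send $\partial_2X$ to $\partial_yX\times\partial_1X$. The image of the tangent plane is associative. The error in (4.2) is $O(\varepsilon)$ and flat on $\{t=0\}$, so $A-I$ is negligible. Lemma 8 proves Proposition 4 in case (C). ∎

### 4.4. Case (B)

Write $u=u_1+iu_2$ and $v=v_1+iv_2$. Use the complex coordinates $(u_1+iv_2,\ u_2+iv_1,\ y-ih)$ on $\mathbb R^6$. Their holomorphic volume form $\Omega$ and Kähler form $\omega_*$ satisfy
$$\operatorname{Re}\Omega=\varphi_0,\qquad\omega_*=\operatorname{Im}(du\wedge dv)+dh\wedge dy.$$
Complex linearity of $\Omega$ gives
$$\omega_*(a,a\times b)=\omega_*(b,a\times b)=\operatorname{Im}\Omega(a,b,a\times b)=0.\tag{4.3}$$

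We deform the cusp into a node, and separate the two branches of the node in the $h$-direction. Let $f=\varepsilon f_0$. Choose an odd function $\chi\in C_c^\infty(\mathbb R)$ equal to $0$ near $0$ and to $1$ near $1$. Put
$$\eta(t_1,y)=e^{-1/f}\chi(t_1/f),$$
extended by zero where $f=0$. It is smooth, $O(\varepsilon)$, and flat over $K$. Let $X$ be given by §4.2, with
$$X(t,y)=\big(t^2/2,\ (t^3-f^2t)/3,\ \eta(t,y),\ y\big)\quad\text{for real }t.$$
Put $\delta=|t^3-f^2t|$, so that $Z=\{t\in\{0,\pm f(y)\}\}$.

**The errors are negligible.** By (4.3), the form $X^*\operatorname{Im}\Omega$ and the components of $X^*\omega_*$ involving $\partial_2$ are flat on $\{t_2=0\}$. Since $X^*\omega_*$ is closed, $\partial_2\,\omega_*(\partial_1X,\partial_yX)$ is flat there too. So, up to a flat term, $\omega_*(\partial_1X,\partial_yX)$ equals its initial value $\partial_1\eta$. That function is flat on $Z$.

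Thus $X^*\omega_*$ and $X^*\operatorname{Im}\Omega$ are $O(\varepsilon)$ and flat on $Z$. Since $\operatorname{dist}(\cdot,Z)\le\delta^{1/3}$, they are negligible.

**Normalization.** The isometry $\iota(u,v,h,y)=(u,-v,-h,y)$ preserves $\varphi_0$. The maps $X(t,y)$ and $\iota X(-t,y)$ therefore have the same Taylor series on $\{t_2=0\}$. After averaging them, the components $u,y$ of $X$ are even in $t$, and $v,h$ are odd.

Now reparametrize in $y$ so that the last component of $X$ is exactly $y$. This changes neither $X$ on $\{t_2=0\}$ nor $dX$ at $t=0$. It preserves the parity, the negligibility of the errors, and the flatness of $X-X_0$ over $K$.

**Proof of (4.1).** Fix $y$. The function $u-t^2/2$ is even and $O(\varepsilon)$, so its $t$-gradient is at most $C\varepsilon|t|$. If $\operatorname{Re}(t\bar t')\ge0$, then $|t+t'|\ge\tau=\max(|t|,|t'|)$, and so
$$|u(t)-u(t')|\ge\tfrac14\tau|t-t'|.\tag{4.4}$$

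The function $v-(t^3-f^2t)/3$ is $O(\varepsilon)$ and vanishes for real $t$. Its $t_2$-derivative is even in $t$, and vanishes at $t=0$ by (4.2). So this function is bounded by $C\varepsilon|t_2||t|^2$. Since $\delta=|t||t-f||t+f|\ge|t|^2|t_2|$, we get $|v|\ge\delta/4$.

Let $\Delta=|X(t,y)-X(t',y)|$. If $\operatorname{Re}(t\bar t')<0$, then parity and (4.4) give
$$\Delta\ge\tfrac14|t||t+t'|,\qquad \Delta\ge|v(t)+v(-t')|\ge\tfrac12\delta(t,y)-C|t+t'|.$$
Hence $\Delta\ge c_0|t|\,\delta(t,y)$ in this case. Since $\delta\le C|t|$, we obtain in both cases
$$\Delta\ge c_0\,\delta(t,y)^2|t-t'|.$$
As $X$ is Lipschitz with last component $y$, inequality (4.1) follows with $\ell=2$.

**Injectivity and immersion.** By (4.1), two distinct points with the same image must both lie in $Z$, over the same $y$. The coordinate $u$ separates $t=0$ from $t=\pm f$. The coordinate $h$ separates $t=f$ from $t=-f$, where it equals $\pm e^{-1/f}$. So $X$ is injective.

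By (4.4), $X$ is an immersion for $t\ne0$. At $t=0$ we have $dv=-\frac13f^2dt$, so it is an immersion there when $y\notin K$.

**The matrix $A$.** Orthonormalize $(\partial_1X,\partial_2X,\partial_yX)$ on $\{\delta>0\}$, and regard the result as a tame complex $3\times3$ matrix $G$. Both $G^*G-I$ and $\operatorname{Im}\det G$ are negligible. So $G'=G(G^*G)^{-1/2}$ is unitary, with determinant negligibly different from $\pm1$.

The sign is $+$, because $\{\delta>0\}$ is connected and $X$ is $C^1$-close to $X_0$ at $|t|=1$. Then
$$A=(\det G')^{-1/3}G'G^{-1}$$
maps the tangent planes to special Lagrangian planes, and $A-I$ is negligible. Lemma 8 proves Proposition 4 in case (B). This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 3

Work near a singular point $x$, and let $\varphi$ be the calibration. The 2-form $*\varphi$ defines a smooth skew-symmetric endomorphism $J$ of norm at most $1$. The eigenvalues of $-J^2$ lie in $[0,1]$. They include $0$, since the ambient dimension is odd. The normal plane of any calibrated $d$-plane lies in the eigenspace of $-J^2$ with eigenvalue $1$.

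Choose $\lambda\in(0,1)$ that is not an eigenvalue of $-J^2$ at $x$. Near $x$, the eigenspaces with eigenvalue below $\lambda$ sum to a smooth nonzero subbundle. Let $Y$ be a nowhere vanishing local section of it. Then $Y$ is orthogonal to the normal planes of $T$, so it is tangent to $T$ almost everywhere.

For every test form $\alpha$ supported near $x$, Cartan's formula gives
$$T(\mathcal L_Y\alpha)=\partial T(\iota_Y\alpha)+T(\iota_Yd\alpha)=0,$$
where $\mathcal L_Y$ is the Lie derivative. So $T$, and with it $\operatorname{Sing}T$, is invariant under the local flow of $Y$. The flow line through $x$ is the required arc. ∎
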